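\documentclass[a4paper, 11pt]{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Sub}{\operatorname{Sub}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\HilH}{\mathscr H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
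\newcommand{\cK}{\mathcal K}

\title{Isotropy and the ideal structure of reduced crossed products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a discrete group $G$ act on a C*-algebra $A$. We give necessary and sufficient conditions for $A$ to separate the ideals in $A\rtimes_r G$, with no restriction on $A$, on $G$ or on the isotropy. One condition concerns representations induced from amenable subgroups. The other concerns a bundle of twisted group C*-algebras, which also parametrizes the maximal ideals. As a consequence, essential freeness in Sierakowski's theorem can be weakened by allowing C*-simple isotropy groups. For countable $G$ and abelian $A$, among other cases, the weakened condition is also necessary. We also construct a locally finite group with a simple twisted group C*-algebra that has several tracial states.
\end{abstract}
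\maketitle

Let $(A,G)$ be a C*-dynamical system with $G$ discrete. One says that $A$ \emph{separates the ideals} in $A\rtimes_r G$ if every ideal $J$ of the reduced crossed product is determined by $J\cap A$. Sierakowski showed that this happens precisely when the action is exact and has the residual intersection property \cite[Theorem 1.10]{Sie}. Building on Archbold and Spielberg \cite{AS}, he deduced that it happens for every exact action that is essentially free on the spectrum $\widehat A$ \cite[Theorem 1.16]{Sie}. Essential freeness is far from necessary. Our purpose is to replace it by conditions that are both necessary and sufficient.

For abelian $A$ much is known. Kawabe \cite{Kaw} characterized the intersection property in terms of amenable subgroups of the isotropy groups, extending the theory of C*-simplicity \cite{KK, BKKO, Ken}. Ozawa \cite{Oza} proved that a minimal action on a compact space has a simple crossed product if one isotropy group is C*-simple. After progress by Hartman and Kalantar \cite{HK}, the converse for countable groups was proved by Bray and Kennedy \cite{BrK} and by Boldrini \cite{Bol}.

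For noncommutative $A$, Kennedy and Schafhauser \cite{KS} characterized the intersection property by the faithfulness of all equivariant pseudo-expectations. They turned this into a dynamical criterion when a cohomological obstruction vanishes. Without that hypothesis, dynamical criteria were obtained by Geffen and Ursu \cite{GU} and by Kennedy, Kroell and Sehnem \cite{KKS}. These treat the intersection property for FC-hypercentral groups, and primality for all groups. We know of no earlier criterion for the intersection property, in terms of isotropy, that covers all systems.

In the first part of the paper we show that every ideal of $A\rtimes_r G$ lies in ideals induced from amenable subgroups of the isotropy groups $G_\pi$, $\pi\in\widehat A$. We call $\pi$ \emph{unconfined} if all representations induced in this way over $\pi$ are weakly equivalent to the regular one (Definition \ref{def:unconf}). In the second part we introduce the \emph{Mackey algebra} $C(A,G)$ (Definition \ref{def:mackey}). It is the reduced C*-algebra of a bundle of twisted groups over the spectrum of the center $Z$ of the injective envelope of $A$. The fibers record the group elements that act by inner automorphisms. The main result is the following, cf.\ Theorem \ref{thm:main}.

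\begin{maintheorem}
For every C*-dynamical system $(A,G)$ with $G$ discrete the following are equivalent.
\begin{itemize}
\item[(i)] $A$ separates the ideals in $A\rtimes_r G$.
\item[(ii)] The action is exact, and the unconfined points are dense in every closed invariant subset of $\widehat A$.
\item[(iii)] The action is exact, and for every invariant ideal $I$ in $A$, each non-zero invariant ideal of $C(A/I,G)$ has non-zero intersection with the center of the injective envelope of $A/I$.
\end{itemize}
\end{maintheorem}

The theorem and its proof have the following consequences.
\begin{itemize}
\item[(a)] Sierakowski's theorem remains true when ``trivial isotropy'' is replaced by ``C*-simple isotropy''. It is even enough that the group algebras $C^*_r(G_\pi,\sigma_\pi)$, twisted by the Mackey obstruction, are simple (Corollary \ref{cor:suff}).
\item[(b)] For countable $G$ the condition of C*-simple isotropy is also necessary in three cases: $A$ is abelian; $A$ is separable with untwisted quotients; $A$ is separable and $G$ is torsion-free hyperbolic (Theorem \ref{thm:converse}). The first case removes minimality from the theorem of Bray, Kennedy and Boldrini.
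\item[(c)] For unital $A$, the crossed product is simple if and only if neither $A$ nor $C(A,G)$ has a non-trivial invariant ideal. More generally we parametrize all its maximal ideals (Corollary \ref{cor:max}).
\item[(d)] Even for non-exact actions, the residual intersection property is equivalent to the invariance of all ideals under the canonical conditional expectation (Theorem \ref{thm:nonexact}).
\end{itemize}

One would like the general criterion to involve only the groups $G_\pi$ and their Mackey obstructions, or only a uniqueness property of traces, as it does for group C*-algebras. Neither is possible, by Example \ref{ex:holonomy} and Theorem \ref{thm:traces}. Every twisted group C*-algebra occurs as a Mackey algebra, and we do not give a group-theoretic test for the simplicity of these algebras.

Several ideas are borrowed. Pushing a state to a point of the Furstenberg boundary goes back to \cite{Oza, Haa, Ken}. Induced ideals containing a given ideal were studied for groupoids in \cite{CN}. The generators of $C(A,G)$ and the use of conditional expectations onto injective envelopes come from \cite{Ham85, Bry, KS, GU}. Reductions to the inner part of an action have predecessors for finite groups \cite{Rie} and for groupoids \cite{BNRSW}. The Baire category argument in (b) follows \cite{BrK}.

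\section{Induced ideals}
\subsection{Notation}
Throughout, $G$ is a discrete group acting by $\alpha$ on a C*-algebra $A$. Ideals are closed and two-sided. States and representations are tacitly extended to multiplier algebras. The canonical unitaries are denoted by $u_g$. For a subgroup $H$ we write $E_H$ for the conditional expectation of $A\rtimes_r G$ onto $A\rtimes_r H$, and we put $E:=E_{\{e\}}$. These maps are faithful. For an invariant ideal $I$ in $A$ set
$$N(I):=\ker\big(A\rtimes_r G\to (A/I)\rtimes_r G\big)=\{b: E(b^*b)\in I\}.$$
The action is \emph{exact} if $N(I)=I\rtimes_r G$ for every $I$. It has the \emph{intersection property} if $J\cap A\neq 0$ for every non-zero ideal $J$ in $A\rtimes_r G$. It has the \emph{residual intersection property} if the same holds for all quotient systems $(A/I,G)$.

For an irreducible representation $\pi$ of $A$ on $\HilH_\pi$ put
$$G_\pi:=\{g:\pi\circ\alpha_g\cong\pi\},\qquad I_\pi:=\bigcap_{g\in G}\ker(\pi\circ\alpha_g).$$
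Choose unitaries $V_h$, $h\in G_\pi$, with $V_h\pi(a)V_h^*=\pi(\alpha_h(a))$. Then $V_gV_h=\sigma_\pi(g,h)V_{gh}$ for a $2$-cocycle $\sigma_\pi$, whose class is the \emph{Mackey obstruction}.

If $K$ is an amenable subgroup and $\tau$ is a covariant representation of $(A,K)$, then the induced representation $\Ind\tau$ is a representation of $A\rtimes_r G$. If $\tau$ is the GNS representation of a state $\omega$, then $\Ind\tau$ is that of $\omega\circ E_K$. The regular representation $\Ind\pi$, induced from $\{e\}$, has kernel $N(I_\pi)$.

A group $H$ is \emph{C*-simple} if $C^*_r(H)$ is simple; this includes the trivial group. We use the following facts about the Furstenberg boundary $\partial_FH$ and a point $y\in\partial_FH$, cf.\ \cite{KK} and \cite[Sections 2--3]{BKKO}.
\begin{itemize}
\item[(F1)] For every probability measure $\mu$ on $\partial_FH$ there is a net $(h_i)$ in $H$ with $h_i\mu\to\delta_y$.
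\item[(F2)] The stabilizer $H_y$ is amenable.
\item[(F3)] If $H$ is not C*-simple, then the regular representation of $H$ is not weakly contained in the quasi-regular representation $\lambda_{H/H_y}$.
\end{itemize}

\subsection{Ideals and amenable subgroups}
\begin{definition}\label{def:unconf}
Let $\pi\in\widehat A$. A \emph{pair over $\pi$} consists of an amenable subgroup $K\leq G_\pi$ and a covariant representation $\tau$ of $(A,K)$ whose restriction to $A$ is a non-zero multiple of $\pi$. We call $\pi$ \emph{unconfined} if $\Ind\tau$ is weakly equivalent to $\Ind\pi$ for every pair $(K,\tau)$ over $\pi$.
\end{definition}

For any pair over $\pi$, the representation $\tau$ is covariant for $(A/I_\pi,K)$. Also $(\Ind\tau)|_A$ is a sum of multiples of the translates of $\pi$. Hence
\begin{equation}\label{eq:pair}
N(I_\pi)\subseteq\ker\Ind\tau,\qquad A\cap\ker\Ind\tau=I_\pi .
\end{equation}
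So $\pi$ is unconfined exactly when the inclusion is always an equality.

\begin{lemma}\label{lem:induce}
Let $J$ be an ideal in $A\rtimes_r G$ and let $\pi\in\widehat A$ vanish on $J\cap A$. Then there is a pair $(K,\tau)$ over $\pi$ with $J\subseteq\ker\Ind\tau$.
\end{lemma}
\begin{proof}
Put $H:=G_\pi$ and $Y:=\partial_FH$. Fix $y\in Y$, and let $K:=H_y$, which is amenable by (F2). Let $\varphi$ be the pure state given by a unit vector $\eta\in\HilH_\pi$. Since $A/(J\cap A)\subseteq(A\rtimes_r G)/J$, it extends to a state $\omega_0$ on $A\rtimes_r G$ that vanishes on $J$. Let $\xi_0$ be the GNS vector of $\omega_0$. The subspace $\overline{A\xi_0}$ carries $\pi$, and $u_g\overline{A\xi_0}$ carries $\pi\circ\alpha_g^{-1}$. For $g\notin H$ these subspaces are therefore orthogonal. Thus $\omega_0=\omega_0\circ E_H$.

Extend $\omega_0|_{A\rtimes_r H}$ to a state of $B:=(A\otimes C(Y))\rtimes_r H$, with GNS representation $\Theta$ and cyclic vector $\xi$. The Hilbert space is spanned by the subspaces $\Theta(fu_h)\overline{\Theta(A)\xi}$ with $f\in C(Y)$ and $h\in H$. Hence $\Theta|_A$ is a multiple of $\pi$, and we may write
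$$\Theta(a)=\pi(a)\otimes1,\quad \Theta(f)=1\otimes\theta(f),\quad \Theta(u_h)=V_h\otimes W_h,\quad \xi=\eta\otimes\zeta .$$
The last identity holds because $\varphi$ is pure. Let $\mu$ be the measure on $Y$ given by $f\mapsto\langle\theta(f)\zeta,\zeta\rangle$.

For $h\in H$ let $\omega_h$ be the state of $B$ given by the vector $\eta\otimes W_h\zeta$. Then
$$\omega_h(a\otimes f)=\varphi(a)\,(h\mu)(f).$$
By Kadison transitivity there is $a_h\in A$ with $\pi(a_h)V_h\eta=\eta$. With $d:=a_hu_h$ we have $\eta\otimes W_h\zeta=\Theta(d)\xi$. So for $b\in J$,
$$\omega_h(E_H(b))=\omega_0(E_H(d^*bd))=\omega_0(d^*bd)=0 .$$

Choose $(h_i)$ as in (F1), and let $\omega_\infty$ be a weak* cluster point of $(\omega_{h_i})$. It is a state with $\omega_\infty(a\otimes f)=\varphi(a)f(y)$, so $C(Y)$ lies in its multiplicative domain. If $h\in H\setminus K$, take $f$ with $f(y)=1$ and $f(h^{-1}y)=0$. Then
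$$\omega_\infty(au_h)=\omega_\infty(au_hf)=f(h^{-1}y)\,\omega_\infty(au_h)=0 .$$
Thus $\omega:=\omega_\infty\circ E_H$ is a state on $A\rtimes_r G$ that extends $\varphi$, vanishes on $J$, and satisfies $\omega=\omega\circ E_K$.

Let $\tau$ be the GNS representation of $\omega|_{A\rtimes_r K}$. As above, $\tau|_A$ is a multiple of $\pi$. Finally $\Ind\tau$ is the GNS representation of $\omega$, so it annihilates the ideal $J$.
\end{proof}

The next statement was proved for exact actions in \cite[Lemma 1.9]{Sie}.

\begin{corollary}\label{cor:ghost}
If $J$ is an ideal in $A\rtimes_r G$ and $I=J\cap A$, then $(J+N(I))\cap A=I$.
\end{corollary}
\begin{proof}
Let $\pi\in\widehat A$ vanish on $I$, and take $(K,\tau)$ from Lemma \ref{lem:induce}. By \eqref{eq:pair} the kernel of $\Ind\tau$ contains $J+N(I)$ and meets $A$ inside $\ker\pi$. Now intersect over $\pi$.
\end{proof}

\begin{proposition}\label{prop:simple}
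If $C^*_r(G_\pi,\sigma_\pi)$ is simple, then $\pi$ is unconfined. This applies in particular when $G_\pi$ is C*-simple.
\end{proposition}
\begin{proof}
Put $H:=G_\pi$. For a $\bar\sigma_\pi$-representation $W$ of a subgroup of $H$, write $\pi\otimes W$ for the covariant representation $(\pi\otimes1,V\otimes W)$. Every pair over $\pi$ has the form $(K,\pi\otimes W)$, and inducing it to $H$ gives $\pi\otimes\Ind_K^HW$. In particular, inducing $\pi$ from $\{e\}$ to $H$ gives $\pi\otimes\lambda$, where $\lambda$ is the regular $\bar\sigma_\pi$-representation.

Since $K$ is amenable, $\Ind_K^HW$ factors through $C^*_r(H,\bar\sigma_\pi)$. This is the conjugate of a simple algebra, so $\Ind_K^HW$ is weakly equivalent to $\lambda$. Tensoring and inducing from $H$ to $G$ preserve weak equivalence, and the first claim follows. The second holds because all reduced twisted C*-algebras of a C*-simple group are simple \cite{BryK}.
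\end{proof}

\subsection{The residual intersection property without exactness}
\begin{theorem}\label{thm:nonexact}
For every C*-dynamical system $(A,G)$ with $G$ discrete the following are equivalent.
\begin{itemize}
\item[(i)] Every ideal $J$ in $A\rtimes_r G$ satisfies $E(J)\subseteq J$, that is, $J\subseteq N(J\cap A)$.
\item[(ii)] The action has the residual intersection property.
\item[(iii)] Every $\pi\in\widehat A$ is unconfined.
\item[(iv)] The unconfined points are dense in every closed invariant subset of $\widehat A$.
\end{itemize}
Moreover, if the unconfined points are dense in $\widehat A$, then the action has the intersection property.
\end{theorem}
\begin{proof}
$(i)\Rightarrow(ii)$ Let $J'$ be an ideal in $(A/I)\rtimes_r G$ that meets $A/I$ trivially. Its preimage $J$ satisfies $J\cap A=I$. Hence $J\subseteq N(I)$ and $J'=0$.

$(ii)\Rightarrow(iii)$ By \eqref{eq:pair}, $\Ind\tau$ is a representation of $(A/I_\pi)\rtimes_r G$ that is faithful on $A/I_\pi$. By (ii) it is faithful.

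$(iii)\Rightarrow(iv)$ is trivial.

$(iv)\Rightarrow(i)$ Let $b\in J$ and $I:=J\cap A$. If $\pi$ is unconfined and vanishes on $I$, then Lemma \ref{lem:induce} gives $J\subseteq N(I_\pi)$, so $\pi(E(b^*b))=0$. Such $\pi$ are dense in the spectrum of $A/I$. Hence $E(b^*b)\in I$.

The last argument with $I=0$ proves the final assertion.
\end{proof}

\begin{corollary}\label{cor:suff}
Let $\Omega$ be the set of $\pi\in\widehat A$ for which $C^*_r(G_\pi,\sigma_\pi)$ is simple. It contains all points with C*-simple isotropy.
\begin{itemize}
\item[(i)] If the action is exact and $\Omega\cap Y$ is dense in $Y$ for every closed invariant $Y\subseteq\widehat A$, then $A$ separates the ideals in $A\rtimes_r G$.
\item[(ii)] If $A$ has no non-trivial invariant ideal and $\Omega\neq\emptyset$, then $A\rtimes_r G$ is simple.
\end{itemize}
\end{corollary}
\begin{proof}
By Proposition \ref{prop:simple} the points of $\Omega$ are unconfined. In case (i), Theorem \ref{thm:nonexact} and exactness give $J\subseteq(J\cap A)\rtimes_r G\subseteq J$ for every ideal $J$. In case (ii) the invariant set $\Omega$ is dense, so the intersection property holds.
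\end{proof}

\section{The Mackey algebra}
\subsection{Inner isotropy}
Let $A^1$ be $A$ if $A$ is unital, and its unitization otherwise. Let $\bar A$ be the injective envelope of $A^1$ and let $Z=C(X)$ be its center. We use the following results of Hamana \cite{Ham79, Ham81, Ham82}; see also \cite[Section 2]{GU}. We abbreviate ``unital completely positive'' by ucp.
\begin{itemize}
\item[(H1)] $\bar A$ is an injective, monotone complete C*-algebra, and $\alpha$ extends uniquely to it. If $w\in\bar A$ and $Aw=0$, then $w=0$.
\item[(H2)] A ucp map on $\bar A$ that is completely isometric on $A^1$ is completely isometric. A ucp map $\bar A\to\bar A$ that fixes $A^1$ pointwise is the identity.
\item[(H3)] $X$ is extremally disconnected, so $Z$ is injective. For a projection $p\in Z$ the ideal $A\cap p\bar A$ has injective envelope $p\bar A$. Let $O(p)\subseteq\widehat A$ be its spectrum. Then $p\mapsto O(p)$ is an isomorphism onto the Boolean algebra of regular open subsets of $\widehat A$.
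\end{itemize}

For $g\in G$ consider the space of intertwiners
$$M_g:=\{w\in\bar A: wa=\alpha_g(a)w\text{ for all }a\in\bar A\}.$$
If $w\in M_g$, then $w^*w$ and $ww^*$ are central, hence equal. The partial isometry in the polar decomposition of $w$ also lies in $M_g$. Adding up a maximal family of such partial isometries with orthogonal supports, we get $v_g\in M_g$ and a projection $p_g\in Z$ with
$$v_g^*v_g=v_gv_g^*=p_g=\alpha_g(p_g),\qquad M_g=Zv_g .$$
This is the usual decomposition of $\alpha_g$ into an inner part on $p_g\bar A$ and a properly outer part on $(1-p_g)\bar A$, cf.\ \cite{Ham85}. We take $v_e=1$. Put
$$c_g:=v_g^*u_g\in\bar A\rtimes_r G .$$
Then $c_g^*c_g=c_gc_g^*=p_g$, and $Zc_g$ is exactly the set of elements of $\bar Au_g$ that commute with $\bar A$. Consequently
$$c_gc_h\in Zc_{gh},\qquad c_g^*\in Zc_{g^{-1}},\qquad u_sc_gu_s^*\in Zc_{sgs^{-1}} .$$

\begin{definition}\label{def:mackey}
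The \emph{Mackey algebra} $C=C(A,G)$ is the closed linear span of the spaces $Zc_g$, $g\in G$. The group $G$ acts on it by $s\mapsto\Ad u_s$.
\end{definition}

For $x\in X$ the set $H_x:=\{g:p_g(x)=1\}$ is a subgroup of $G$. Write $c_gc_h=\sigma(g,h)c_{gh}$ with $\sigma(g,h)\in Zp_gp_h$. Evaluation at $x$ gives a $2$-cocycle $\sigma_x$ on $H_x$. The GNS representation of the state $c\mapsto E(c)(x)$ is a surjection
$$\lambda_x\colon C\to C^*_r(H_x,\sigma_x).$$
It sends $c_g$ to the canonical unitary if $g\in H_x$, and to $0$ otherwise. The family $(\lambda_x)_{x\in X}$ is faithful because $E$ is. So $C$ is the reduced algebra of the bundle of twisted groups $(H_x,\sigma_x)$.

\begin{example}\label{ex:basic}
If all $\alpha_g$ with $g\neq e$ are properly outer on $\bar A$, then $C=Z$. If $A$ is prime, then $X$ is a point and $C=C^*_r(H,\sigma)$, where $H$ is the normal subgroup of elements that are inner on $\bar A$. If $V$ is a $\bar\sigma$-representation of $G$ and $G$ acts on the compact operators $\cK$ by $\Ad V$, then $C(\cK,G)=C^*_r(G,\sigma)$.
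\end{example}

\subsection{Conditional expectations and ideals}
Let $\cE$ be the convex set of all conditional expectations $\bar A\rtimes_r G\to\bar A$. We do not require equivariance. Each $\Phi\in\cE$ is an $\bar A$-bimodule map, so $\Phi(C)\subseteq Z$ and $\Phi(u_g)\in M_g$. Hence $\Phi(u_g)=p_g\Phi(u_g)=v_g\Phi(c_g)$, and for finite sums
\begin{equation}\label{eq:phi}
\Phi\Big(\sum_g a_gu_g\Big)=\sum_g a_gv_g\Phi(c_g).
\end{equation}
In particular $\Phi$ is determined by its restriction to $C$. For a subset $S$ of $\bar A\rtimes_r G$ put $\cE(S):=\{\Phi\in\cE:\Phi(S)=0\}$. We shall compare the two sets
\begin{align*}
\cJ&:=\{\text{ideals }J\text{ in }A\rtimes_r G\text{ with }J\cap A=0\},\\
\cL&:=\{\text{invariant ideals }L\text{ in }C\text{ with }L\cap Z=0\}.
\end{align*}

Let $J\in\cJ$. By injectivity the inclusion $A^1\to\bar A$ extends to a ucp map on $(A^1\rtimes_r G)/J$. Lift this map to $A^1\rtimes_r G$ and extend it to $\bar A\rtimes_r G$. By (H2) the result lies in $\cE$, so $\cE(J)\neq\emptyset$. Since $u_gJu_h=J$, every $\Phi\in\cE(J)$ vanishes on the ideal $\bar J$ that $J$ generates in $\bar A\rtimes_r G$. Define
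$$J^\sharp:=\{c\in C:\Phi(c^*c)=0\text{ for all }\Phi\in\cE(J)\}.$$
This is a closed left ideal in $C$ that meets $Z$ trivially. The set $\cE(J)$ is stable under $\Phi\mapsto\Phi\circ\Ad w$ for unitaries $w\in C$, and under $\Phi\mapsto\alpha_s^{-1}\circ\Phi\circ\Ad u_s$ for $s\in G$. Therefore $J^\sharp\in\cL$.

The next lemma is the key step.

\begin{lemma}\label{lem:key}
Let $J\in\cJ$. Every conditional expectation $\psi\colon C\to Z$ that vanishes on $J^\sharp$ extends to an element of $\cE(J)$. In particular $\cE(J^\sharp)=\cE(J)$.
\end{lemma}
\begin{proof}
\emph{Step 1. If $d\in C$ is self-adjoint and $\Phi(d)\geq0$ for all $\Phi\in\cE(J)$, then $\psi(d)\geq0$.}

It is enough to show that the negative part $d_-$ lies in $J^\sharp$. Suppose that $z:=\Phi(d_-^2)\neq0$ for some $\Phi\in\cE(J)$. Choose a non-zero projection $r\in Z$ such that $rz$ is invertible in $rZ$, and put $y:=d_-(rz)^{-1/2}\in rC$. Since $y$ commutes with $\bar A$ and $\Phi(y^2)=r$, the map
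$$\Phi'(b):=\Phi(yby)+(1-r)\Phi(b)$$
belongs to $\cE(J)$. Thus
$$0\leq r\Phi'(d)=-(rz)^{-1}\Phi(d_-^3),$$
and so $r\Phi(d_-^3)=0$. This contradicts the Cauchy--Schwarz inequality $z^2\leq\Phi(d_-)\Phi(d_-^3)$ in $C(X)$.

\emph{Step 2. Given a finite set $F\subseteq G$, a number $\varepsilon>0$ and a non-zero projection $p\in Z$, there are $\Phi\in\cE(J)$ and a non-zero projection $q\leq p$ in $Z$ with $\|q(\Phi(c_g)-\psi(c_g))\|<\varepsilon$ for all $g\in F$.}

Suppose not, and let $U\subseteq X$ be the support of $p$. By continuity in $x$, the vectors
$$k(\Phi,x):=\big(\Phi(c_g)(x)-\psi(c_g)(x)\big)_{g\in F}\in\C^F$$
have Euclidean norm at least $\varepsilon$ for all $\Phi\in\cE(J)$ and $x\in U$. They have norm at most $2|F|^{1/2}$, and for fixed $x$ they form a convex set. So for each $x\in U$ there is a unit vector $\beta$ with $\operatorname{Re}\langle k(\Phi,x),\beta\rangle\geq\varepsilon$ for all $\Phi$. Letting $\beta$ run through a sufficiently fine finite subset of the unit sphere, we cover $U$ by finitely many closed sets
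$$U_\beta:=\{x\in U:\operatorname{Re}\langle k(\Phi,x),\beta\rangle\geq\varepsilon/2\text{ for all }\Phi\in\cE(J)\}.$$
One of them contains a non-empty clopen set, with characteristic function $q$, say. Put
$$h:=\operatorname{Re}\sum_{g\in F}\bar\beta_gc_g,\qquad d:=q\big(h-\psi(h)-\varepsilon/2\big).$$
Then $\Phi(d)\geq0$ for all $\Phi\in\cE(J)$, while $\psi(d)=-\varepsilon q/2$. This contradicts Step 1.

\emph{Step 3. Construction of the extension.}

For a finite sum $b=\sum_{g\in F}a_gu_g$ with $a_g\in\bar A$ define
$$\Psi(b):=\sum_{g\in F}a_gv_g\psi(c_g).$$
Let $0\leq t<\|\Psi(b)\|$, and let $p\in Z$ be the central support of $(|\Psi(b)|-t)_+$. Then $\|q\Psi(b)\|>t$ for every non-zero projection $q\leq p$ in $Z$. Taking $q$ and $\Phi$ from Step 2 and using \eqref{eq:phi}, we obtain
$$t<\|q\Phi(b)\|+\varepsilon\sum_g\|a_g\|\leq\|b+\bar J\|+\varepsilon\sum_g\|a_g\|.$$
Hence $\|\Psi(b)\|\leq\|b+\bar J\|$. So $\Psi$ extends to a contractive projection of $\bar A\rtimes_r G$ onto $\bar A$ that vanishes on $\bar J$. By Tomiyama's theorem $\Psi\in\cE(J)$. For $z\in Z$ we have $\Psi(zc_g)=zv_g^*v_g\psi(c_g)=\psi(zc_g)$, so $\Psi$ extends $\psi$.

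Finally, $\cE(J)\subseteq\cE(J^\sharp)$ by the Schwarz inequality. The converse follows by taking $\psi=\Phi|_C$ and using \eqref{eq:phi}.
\end{proof}

Now let $L\in\cL$. As $Z$ is injective, there is a conditional expectation $C\to Z$ that vanishes on $L$. We have $0^\sharp=0$ because $E$ is faithful, so Lemma \ref{lem:key} with $J=0$ shows that $\cE(L)\neq\emptyset$. Put
\begin{align*}
\widetilde L&:=\{b\in\bar A\rtimes_r G:\Phi(b^*b)=0\text{ for all }\Phi\in\cE(L)\},\\
L^\flat&:=\widetilde L\cap(A\rtimes_r G).
\end{align*}
The closed left ideal $\widetilde L$ is stable under right multiplication by $\bar A$. It is also stable under right multiplication by each $u_s$, since $L$ is invariant. So $\widetilde L$ is an ideal. It contains $L$ and meets $\bar A$ trivially, and hence $L^\flat\in\cJ$.

\begin{lemma}\label{lem:flat}
For $L\in\cL$ we have $\cE(L^\flat)=\cE(L)$.
\end{lemma}
\begin{proof}
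The inclusion $\cE(L)\subseteq\cE(L^\flat)$ follows from the Schwarz inequality. Let $\Phi\in\cE(L^\flat)$. If $b\in\widetilde L\cap(A^1\rtimes_r G)$, then $Ab\subseteq L^\flat$. Thus $A\Phi(b)=0$, and $\Phi(b)=0$ by (H1). So $\Phi$ induces a ucp map on the image of $A^1\rtimes_r G$ in $(\bar A\rtimes_r G)/\widetilde L$.

By injectivity there is then a ucp map $\Phi'\colon\bar A\rtimes_r G\to\bar A$ that vanishes on $\widetilde L$ and agrees with $\Phi$ on $A^1\rtimes_r G$. By (H2) it lies in $\cE$. Since $\Phi'(u_g)=\Phi(u_g)$ for all $g$, we get $\Phi=\Phi'\in\cE(L)$.
\end{proof}

\begin{theorem}\label{thm:corr}
Let $(A,G)$ be a C*-dynamical system with $G$ discrete. The maps $J\mapsto J^\sharp$ and $L\mapsto L^\flat$ send non-zero ideals to non-zero ideals. They restrict to mutually inverse bijections between the maximal elements of $\cJ$ and those of $\cL$. In particular, the action has the intersection property if and only if every non-zero invariant ideal of $C(A,G)$ has non-zero intersection with $Z$.
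\end{theorem}
\begin{proof}
An ideal in $\cJ$ or $\cL$ is zero exactly when $E$ vanishes on it. So the first claim follows from Lemmas \ref{lem:key} and \ref{lem:flat}. The two maps preserve inclusions, and the same lemmas give $J\subseteq J^{\sharp\flat}$ and $L\subseteq L^{\flat\sharp}$.

If $J$ is maximal, then $J=J^{\sharp\flat}$. If in addition $J^\sharp\subseteq L\in\cL$, then $J\subseteq L^\flat$. Hence $J=L^\flat$ and $L\subseteq L^{\flat\sharp}=J^\sharp$. So $J^\sharp$ is maximal. The argument for $L$ is symmetric.
\end{proof}

\begin{theorem}\label{thm:main}
For every C*-dynamical system $(A,G)$ with $G$ discrete the following are equivalent.
\begin{itemize}
\item[(i)] $A$ separates the ideals in $A\rtimes_r G$.
\item[(ii)] The action is exact, and the unconfined points are dense in every closed invariant subset of $\widehat A$.
\item[(iii)] The action is exact, and for every invariant ideal $I$ in $A$, each non-zero invariant ideal of $C(A/I,G)$ has non-zero intersection with the center of the injective envelope of $A/I$.
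\end{itemize}
\end{theorem}
\begin{proof}
By \cite[Theorem 1.10]{Sie}, (i) holds if and only if the action is exact and has the residual intersection property. Apply Theorem \ref{thm:nonexact} for (ii), and Theorem \ref{thm:corr} to each quotient for (iii).
\end{proof}

No exactness is needed for the following description.

\begin{corollary}\label{cor:max}
Let $A$ be unital. The maximal ideals of $A\rtimes_r G$ are in bijection with the pairs $(I,L)$, where $I$ is a maximal invariant ideal of $A$ and $L$ is a maximal invariant ideal of $C(A/I,G)$. The crossed product is simple if and only if neither $A$ nor $C(A,G)$ has a non-trivial invariant ideal.
\end{corollary}
\begin{proof}
Let $M$ be a maximal ideal and $I:=M\cap A$. By Corollary \ref{cor:ghost} the ideal $M+N(I)$ is proper, so $N(I)\subseteq M$. If $I'\supsetneq I$ is an invariant ideal, then $I'\rtimes_r G$ maps onto the simple quotient by $M$. An approximate unit of $I'$ therefore converges to $1$ in $A/I$, so $I'=A$. Thus $I$ is a maximal invariant ideal. Passing to $A/I$, we may assume that $A$ has no non-trivial invariant ideal.

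In that case $\cJ$ consists of all proper ideals. If $p\in Z$ is a non-zero projection, then finitely many translates of $O(p)$ cover the compact space $\widehat A$. So $Z$ has no non-trivial invariant ideal, and $\cL$ consists of all proper invariant ideals of $C$. Both claims now follow from Theorem \ref{thm:corr}.
\end{proof}

\subsection{The Mackey algebra and C*-simple isotropy}
We now use Theorem \ref{thm:corr} to prove converses to Corollary \ref{cor:suff}. Call $(A,G)$ \emph{untwisted} if the $v_g$ can be chosen so that
$$c_gc_h=p_gp_hc_{gh},\qquad u_sc_gu_s^*=c_{sgs^{-1}}\qquad(g,h,s\in G).$$
This is a condition of the same kind as vanishing obstruction in \cite{KS}. If $A$ is abelian, it holds with $v_g=p_g$.

Let $\Sub(G)\subseteq\{0,1\}^G$ be the compact space of subgroups of $G$. The map $x\mapsto H_x$ from $X$ to $\Sub(G)$ is continuous and equivariant. For $H\in\Sub(G)$ and $f\in C^*_r(H)$ put
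$$\|f\|_H:=\inf\{\|\lambda_{H/K}(f)\|:K\leq H\text{ amenable}\}.$$
We write $\|f\|_r$ for the reduced norm. For $f\in\C[G]$ it does not depend on the subgroup containing the support of $f$. The next lemma is a quantitative form of the result of Bray and Kennedy \cite{BrK} that the C*-simple subgroups of a countable group form a $G_\delta$ set.

\begin{lemma}\label{lem:closed}
The infimum above is attained, and $\|\cdot\|_H$ is a C*-seminorm with $\|1\|_H=1$. For $f\in\C[G]$ and $t\geq0$ the set
$$S(f,t):=\{H\in\Sub(G):f\in\C[H],\ \|f\|_H\leq t\}$$
is closed. A subgroup fails to be C*-simple if and only if it lies in some $S(f,t)$ with $f\in\Q(i)[G]$ and rational $t<\|f\|_r$.
\end{lemma}
\begin{proof}
Fix $y\in\partial_FH$. An amenable subgroup $K\leq H$ fixes a probability measure on $\partial_FH$. By (F1) and compactness, some net of conjugates of $K$ converges to a subgroup $K'\leq H_y$. Then $\lambda_{H/K'}$ is weakly contained in $\lambda_{H/K}$. As $H_y$ is amenable, $\lambda_{H/H_y}$ is weakly contained in $\lambda_{H/K'}$. Hence $\|f\|_H=\|\lambda_{H/H_y}(f)\|$ for all $f$. This proves the first claim, and together with (F3) it proves the last.

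Let $H_i\to H$ with $H_i\in S(f,t)$, and let $K_i\leq H_i$ attain the infimum. We may assume that $K_i\to K\leq H$. Each finitely generated subgroup of $K$ eventually lies in $K_i$, so $K$ is amenable. Extend characteristic functions linearly to $\C[G]$. For $h\in\C[H]$ we eventually have
$$1_{K_i}(h^*f^*fh)\leq t^2\,1_{K_i}(h^*h).$$
Passing to the limit gives $\|\lambda_{H/K}(f)\|\leq t$.
\end{proof}

\begin{proposition}\label{prop:generic}
Let $G$ be countable and suppose that the action has the intersection property. If $(A,G)$ is untwisted, or if $G$ is torsion-free hyperbolic, then $H_x$ is C*-simple for a comeager set of $x\in X$.
\end{proposition}
\begin{proof}
Assume that the conclusion fails. We construct a non-zero $L\in\cL$, which contradicts Theorem \ref{thm:corr}.

Suppose first that the system is untwisted, so that $\lambda_x(C)=C^*_r(H_x)$. Then
$$\|c\|':=\sup_{x\in X}\|\lambda_x(c)\|_{H_x}$$
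is a C*-seminorm on $C$ that agrees with the norm on $Z$. It is invariant, since $\Ad u_s$ induces the conjugation isomorphisms $C^*_r(H_x)\to C^*_r(sH_xs^{-1})$, which preserve the seminorms. So its kernel $L$ lies in $\cL$.

By Lemma \ref{lem:closed} and our assumption, there are $f$ and $t<\|f\|_r$ such that $\{x:H_x\in S(f,t)\}$ contains a non-empty clopen set. Let $q$ be the characteristic function of that clopen set and put $c:=q\sum_gf(g)c_g$. Then $\|c\|'\leq t<\|f\|_r\leq\|c\|$. Hence $L\neq0$.

Suppose next that $G$ is torsion-free hyperbolic. Its non-cyclic subgroups are C*-simple \cite{DGO}. So there is $g\neq e$ such that the closed set $\{x:H_x=\langle g\rangle\}$ has non-empty interior $U$. By (H3) the set $U$ is clopen; let $q$ be its characteristic function. The normalizer $N$ of $\langle g\rangle$ is infinite cyclic. We have $sU=U$ for $s\in N$, and $sU\cap U=\emptyset$ for $s\notin N$.

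The algebra $qC$ is generated by $qZ$ and the unitary $qc_g$. Each $\lambda_x(c_g)$ with $x\in U$ has full spectrum, so $qC\cong C(U\times\T)$. Since $qu_g=v_g\,qc_g$ commutes with $qC$, the group $N$ acts on $U\times\T$ through the finite group $N/\langle g\rangle$. The orbit of $U\times\{1\}$ is therefore closed, and its fiber over each point of $U$ is finite and non-empty. The functions vanishing on this orbit form a non-zero $N$-invariant ideal $L_0$ in $qC$ with $L_0\cap Z=0$. The translates of $L_0$ indexed by $G/N$ lie under mutually orthogonal projections of $Z$. Their direct sum is the required $L$.
\end{proof}

It remains to compare the groups $H_x$ with the groups $G_\pi$. Let $P$ be the pure state space of $A$. It is a Baire space, and the map $\varphi\mapsto\pi_\varphi$ onto $\widehat A$ is continuous and open. We need one further published result, due to Hamana and Kishimoto \cite[Theorem 7.4]{Ham85}, \cite{Kis}; see also \cite[Theorem 2.10]{KM} and \cite[Theorem 2.25]{GU}.
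\begin{itemize}
\item[(K)] Let $\beta$ be an automorphism of a C*-algebra $D$ whose extension to the injective envelope has no inner part. Then for every $a\in D$ and every non-zero hereditary subalgebra $B\subseteq D$,
$$\inf\{\|ba\beta(b)\|:b\in B,\ b\geq0,\ \|b\|=1\}=0 .$$
\end{itemize}
The following lemma is a variant of arguments in \cite{OP, KM}.

\begin{lemma}\label{lem:transfer}
Let $A$ be separable or abelian, and let $g\in G$. For a comeager set of $\varphi\in P$, either $\pi_\varphi\in O(p_g)$ and $g\in G_{\pi_\varphi}$, or $\pi_\varphi\in O(1-p_g)$ and $g\notin G_{\pi_\varphi}$.
\end{lemma}
\begin{proof}
The open set $O(p_g)\cup O(1-p_g)$ is dense, so we may treat its two pieces separately.

We claim that the points of $O(p_g)$ not fixed by $g$ form a nowhere dense set. Otherwise they are dense in the spectrum $O$ of a non-zero ideal $D\subseteq A\cap p_g\bar A$. Let $\Lambda$ be the dense subset of $\widehat A$ formed by the non-fixed points of $O$ and all points outside $O$. Extend each $\pi\in\Lambda$ to a ucp map $\theta_\pi\colon\bar A\to B(\HilH_\pi)$. The direct sum of these maps is isometric by (H2). The operator $\theta_\pi(v_g)$ intertwines $\pi$ and $\pi\circ\alpha_g$. So for $a\in D$ and all $\pi\in\Lambda$,
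$$\theta_\pi(av_g)=\pi(a)\theta_\pi(v_g)=0 .$$
This is absurd, since $\|av_g\|=\|a\|$.

Now put $D:=A\cap(1-p_g)\bar A$. By (H3), statement (K) applies to $\alpha_g|_D$. If $A$ is abelian, it says that the closed set of fixed points in $\widehat D$ has empty interior, and we are done.

Let $A$ be separable. For $a\in D$ and $n\geq1$, let $P_{a,n}$ be the set of pure states $\varphi$ of $D$ for which there is $b\in D$ with
$$0\leq b\leq1,\qquad\varphi(b)>1-1/n,\qquad\|ba\alpha_g(b)\|<1/n .$$
This set is open. By excision \cite{AAP}, every non-empty open set of pure states contains all pure states that have norm one on some fixed non-zero hereditary subalgebra. Hence $P_{a,n}$ is dense, by (K).

Let $\varphi$ lie in $P_{a,n}$ for all $n$ and all $a$ in a countable dense subset of $D$. Let $\pi=\pi_\varphi$ have cyclic vector $\eta$, and suppose that $g\in G_\pi$. For $b$ as above we have $\|\pi(b)\eta-\eta\|^2\leq1/n$ and
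$$|\langle\pi(a)V_g\pi(b)\eta,\pi(b)\eta\rangle|=|\langle\pi(ba\alpha_g(b))V_g\eta,\eta\rangle|<1/n .$$
Thus $\langle\pi(a)V_g\eta,\eta\rangle=0$ for all $a\in D$. This contradicts the irreducibility of $\pi|_D$.
\end{proof}

\begin{theorem}\label{thm:converse}
Let $G$ be countable, and assume one of the following.
\begin{itemize}
\item[(a)] $A$ is abelian.
\item[(b)] $A$ is separable and every quotient system $(A/I,G)$ is untwisted.
\item[(c)] $A$ is separable and $G$ is torsion-free hyperbolic.
\end{itemize}
Then the action has the intersection property if and only if the points with C*-simple isotropy are dense in $\widehat A$. Moreover, $A$ separates the ideals in $A\rtimes_r G$ if and only if the action is exact and these points are dense in every closed invariant subset of $\widehat A$.
\end{theorem}
\begin{proof}
The hypotheses pass to quotients. So by \cite[Theorem 1.10]{Sie} it is enough to prove the first equivalence. Sufficiency follows from Proposition \ref{prop:simple} and Theorem \ref{thm:nonexact}.

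Assume the intersection property. By Lemma \ref{lem:closed}, the subgroups that are not C*-simple form a countable union of closed sets $S_n$. By Proposition \ref{prop:generic}, each set $\{x:H_x\in S_n\}$ is nowhere dense. Let $P_0\subseteq P$ be a comeager set on which the conclusion of Lemma \ref{lem:transfer} holds for all $g$.

For finite sets $F_0\subseteq F\subseteq G$ consider the basic open set $Q=\{H:H\cap F=F_0\}$ in $\Sub(G)$. The characteristic function of $\{x:H_x\in Q\}$ is
$$p_Q=\prod_{g\in F_0}p_g\prod_{g\in F\setminus F_0}(1-p_g).$$
If $\varphi\in P_0$ and $\pi_\varphi\in O(p_Q)$, then $G_{\pi_\varphi}\in Q$. For fixed $n$, the projections $p_Q$ with $Q\cap S_n=\emptyset$ have supremum $1$. By (H3) the union of the corresponding sets $O(p_Q)$ is dense and open in $\widehat A$. Hence $G_{\pi_\varphi}\notin S_n$ for a comeager set of $\varphi$.

Intersecting over $n$, we find that $G_{\pi_\varphi}$ is C*-simple for a comeager, hence dense, set of $\varphi\in P$.
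\end{proof}

\begin{remark}
Hyperbolic groups are exact, cf.\ \cite{BO}. So in case (c), which includes the finitely generated free groups, the theorem says the following. The algebra $A$ fails to separate the ideals precisely when some closed invariant subset of $\widehat A$ has a non-empty relatively open part on which all isotropy groups are infinite cyclic.
\end{remark}

\subsection{Further remarks}
We finish by showing that the conditions of Theorem \ref{thm:main} cannot be simplified in three natural ways.

\begin{remark}
Exactness cannot be dropped, as is already known. Let $G$ be countable and not exact, and let $A=\ell^\infty(G)$. The action on $\widehat A=\beta G$ is free. But $N(c_0(G))$ is the ghost ideal of the uniform Roe algebra, and it is strictly larger than $c_0(G)\rtimes_r G$ by Roe and Willett \cite{RW}.
\end{remark}

The action on $\widehat A$ and the Mackey obstructions together do not determine whether $A$ separates the ideals.

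\begin{example}\label{ex:holonomy}
Let $A=C(\T)\otimes\cK(\ell^2(\Z))$. Let $S$ be the bilateral shift and $D_t:=\operatorname{diag}(t^n)$ for $t\in\T$, so that $D_tSD_t^*=tS$. Let $\rho$ be the automorphism of $C(\T)$ induced by a rotation $\theta\in\T$ of infinite order. The commuting automorphisms $\id\otimes\Ad S$ and $\rho\otimes\Ad D_t$ define an action of $\Z^2$.

The induced action on $\widehat A=\T$ is minimal and does not depend on $t$. All isotropy groups equal $\Z\times\{0\}$, and all Mackey obstructions vanish. The crossed product by the first generator is $A\otimes C^*(c)$, where $c=S^*u_{(1,0)}$. The second generator multiplies $c$ by $\bar t$. Hence $A\rtimes_r\Z^2$ is stably isomorphic to the crossed product of a rotation of $\T^2$ with angles $\theta$ and $t$. It is simple if $\theta$ and $t$ are multiplicatively independent, and it is not simple if $t=1$.
\end{example}

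For amenable $G$, a twisted group C*-algebra with a unique tracial state is simple. The converse holds for FC-hypercentral groups; see \cite{BeOm, Oml}. We have not found the general converse decided in the literature. It is false.

\begin{theorem}\label{thm:traces}
There are a countable locally finite group $G$ and a $2$-cocycle $\sigma$ with values $\pm1$ such that $C^*_r(G,\sigma)$ is simple and has more than one tracial state.
\end{theorem}
\begin{proof}
We construct finite affine spaces $Y_n$ over $\F_2$, with affine actions of finite elementary abelian $2$-groups $\Gamma_n$. Start with $Y_0=\F_2$ and $\Gamma_0$ trivial.

Let $Y_n$ have dimension $k$. A finite $2$-group of matrices over $\F_2$ is unitriangular in a suitable basis. So there are affine coordinates $y_1,\dots,y_k$ on $Y_n$ such that, for each $\gamma\in\Gamma_n$, the difference $(\gamma y)_i-y_i$ depends only on $y_1,\dots,y_{i-1}$. Choose an elementary abelian $2$-group $R$ of even order $m$ with
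$$(1-1/m)^k\geq1-2^{-n-3},$$
and put $S_n:=R^k$. Let $Y_{n+1}$ be the affine space of all maps $f\colon S_n\to Y_n$ such that each coordinate $f_i$ depends only on $s_1,\dots,s_i$ and
\begin{equation}\label{eq:parity}
\sum_{s_i\in R}f_i(s_1,\dots,s_i)=1\qquad\text{for all }s_1,\dots,s_{i-1}\in R .
\end{equation}
Let $\Gamma_{n+1}:=\Gamma_n\times S_n$ act by $((\gamma,s)f)(s'):=\gamma f(s'+s)$. This preserves $Y_{n+1}$. Indeed, $\gamma$ changes $f_i$ by a function of $s_1,\dots,s_{i-1}$, and $m$ is even. Evaluation at $0$ is an affine $\Gamma_n$-equivariant map $Y_{n+1}\to Y_n$. We need two observations.
\begin{itemize}
\item[(1)] Every $f\in Y_{n+1}$ maps $S_n$ onto $Y_n$. For by \eqref{eq:parity}, each function $f_i(s_1,\dots,s_{i-1},\cdot\,)$ is non-constant, so the coordinates can be prescribed one after another.
\item[(2)] Fix $r\in R\setminus\{0\}$. For $y\in Y_n$ the formula $f^y_i(s):=y_i+\delta_{s_i,r}$ defines $f^y\in Y_{n+1}$ with $f^y(0)=y$. Moreover $f^y(s)=y$ for a proportion $(1-1/m)^k$ of the $s\in S_n$.
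\end{itemize}

Let $Y:=\varprojlim Y_n$ and $\Gamma:=\bigcup_n\Gamma_n$. After a choice of origin, $Y$ is a compact abelian group of exponent $2$, and $\Gamma$ acts on it by affine homeomorphisms. By (1), every $S_n$-orbit in $Y$ maps onto $Y_n$. So the action is minimal.

For $j\in Y_0$ define $y=(y^n)\in Y$ by $y^0:=j$ and $y^{n+1}:=f^{y^n}$. The $Y_n$-component of $(\gamma,s)y$ is $\gamma y^{n+1}(s)$. By (2) and induction, the $Y_0$-component of $\gamma y$ equals $j$ for a proportion at least
$$\prod_{l\geq0}(1-2^{-l-3})\geq3/4$$
of the $\gamma\in\Gamma_n$. A cluster point of the averages of $\delta_{\gamma y}$ over $\Gamma_n$ is thus an invariant probability measure that gives mass at least $3/4$ to the fiber over $j$. The two choices of $j$ give different measures.

Replace $\Gamma$ by its quotient that acts faithfully. A faithful minimal action of an abelian group is free. So $C(Y)\rtimes_r\Gamma$ is simple \cite{AS}, and the two measures give two tracial states on it.

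Since the action is affine, the unitaries $\pm\chi u_\gamma$ with $\chi\in\widehat Y$ and $\gamma\in\Gamma$ form a group. It spans a dense subalgebra. Its quotient $G$ by $\{\pm1\}$ is an extension of $\Gamma$ by $\widehat Y$, and so it is countable and locally finite. The Haar measure of $Y$, composed with $E$, is a faithful trace that vanishes on all these unitaries except $\pm1$. Therefore $C(Y)\rtimes_r\Gamma\cong C^*_r(G,\sigma)$, where $\sigma$ is a cocycle of the central extension.
\end{proof}

\begin{remark}
Let this group act on $\cK$ as in Example \ref{ex:basic}. The crossed product is simple. By Lemma \ref{lem:key} and \eqref{eq:phi}, the equivariant elements of $\cE$ correspond to the tracial states of $C^*_r(G,\sigma)$, so there are several of them. Thus the invariant ideals in Theorem \ref{thm:corr} cannot be traded for the uniqueness of an equivariant conditional expectation, even when $A=\cK$ and $G$ is locally finite.
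\end{remark}

\end{document}
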